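# The Weyl problem for arbitrary convex sets in hyperbolic 3-space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that closed convex subsets of $\mathbb H^3$ of dimension at least two correspond bijectively to complete conformal metrics of curvature $\ge -1$ on open subsets of the Riemann sphere. No regularity, finiteness or symmetry is assumed. This answers a question of Schlenker. It follows that a quasicircle is determined by the gluing map of its convex hull, and that a compact hyperbolic 3-manifold with arbitrary convex boundary is determined by its boundary metric. We also show that the uniqueness conjectured by Luo and Wu is equivalent to conformal rigidity, and is therefore false in general. The rigidity proof is a short fixed-point count.

## 1. Introduction

### 1.1 Results

We identify $\mathbb H^3$ with the Poincaré ball $B\subset\mathbb R^3$ and write $d_H$ for its distance. A *convex set* is a closed convex $X\subset\mathbb H^3$ of dimension at least 2. Its ideal boundary is $\Lambda(X)=\overline X\cap S^2$. Its *full boundary*
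$$\Sigma(X)=\partial X\cup\Lambda(X)$$
is a topological sphere, oriented by its outer side.

If $\dim X=2$, we call $X$ *degenerate*. Then $\Sigma(X)$ is the double of the disc $\overline X$, with one sheet for each side, and $\partial X=\Sigma(X)\setminus\Lambda(X)$. Points of $\Sigma(X)$ are regarded as points of $\mathbb R^3$ when convenient.

The surface $\partial X$ carries its intrinsic metric, in which distinct components are at infinite distance. Each component is a complete surface of curvature $\ge-1$ in Alexandrov's sense, a *CBB($-1$) surface*. Such a surface has a canonical conformal structure [Re].

A *boundary datum* $(U,d)$ is an open set $U\subset\hat{\mathbb C}$ with, on each component, a complete CBB($-1$) metric inducing the standard conformal structure.

A *Sobolev parametrization* of $X$ is an orientation-preserving homeomorphism $\varphi:\hat{\mathbb C}\to\Sigma(X)$ belonging to $W^{1,2}(\hat{\mathbb C},\mathbb R^3)$. It is *conformal* if $|\varphi_x|=|\varphi_y|$ and $\varphi_x\cdot\varphi_y=0$ almost everywhere. A *realization* of $(U,d)$ is a convex set $X$ with a conformal parametrization that maps $(U,d)$ isometrically onto $\partial X$.

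**Theorem A.** *Every boundary datum has a realization, unique up to orientation-preserving isometries of $\mathbb H^3$. Every convex set realizes a boundary datum, unique up to Möbius transformations.*

Uniqueness comes from a more flexible statement. Say that $\Lambda\subset S^2$ is *dense at* $\xi\in\Lambda$ if $\operatorname{dist}(\eta,\Lambda)=o(|\eta-\xi|)$ as $\eta\to\xi$ in $S^2$. This holds at Lebesgue density points. Given $f:\Sigma(X_1)\to\Sigma(X_2)$, call $\xi\in\Lambda(X_1)$ a *conformal point* if $\Lambda(X_1)$ is dense at $\xi$ and
$$f(x)=f(\xi)+A(x-\xi)+o(|x-\xi|)\qquad(x\to\xi\text{ in }\Sigma(X_1)),$$
where $A$ is orthogonal projection to $T_\xi S^2$ followed by an orientation-preserving similarity onto $T_{f(\xi)}S^2$.

**Theorem B.** *Let $X_1,X_2\ne\mathbb H^3$ be convex sets. Let $f:\Sigma(X_1)\to\Sigma(X_2)$ be an orientation-preserving homeomorphism that maps $\partial X_1$ isometrically onto $\partial X_2$. Suppose that*
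$$\{(\xi,f(\xi)):\ \xi\in\Lambda(X_1)\text{ is not a conformal point}\}\subset\mathbb R^6$$
*has zero Hausdorff measure $\mathcal H^2$. Then an orientation-preserving isometry of $\mathbb H^3$ maps $X_1$ onto $X_2$ and agrees with $f$ on $\partial X_1$.*

For $K\in[-1,0)$, a quasicircle $C$ spans two convex surfaces of constant curvature $K$. For $K=-1$ they bound its convex hull. Parametrizing them isometrically by half-planes and comparing boundary values gives a quasisymmetric *gluing map* $\Phi_K(C)$. Curves and maps are normalized at $0,1,\infty$ as in [BDMS].

**Corollary C.** *For every $K\in[-1,0)$, the map $\Phi_K$ is a bijection from normalized quasicircles onto universal Teichmüller space.*

**Corollary D.** *Let $M_1,M_2$ be compact connected hyperbolic 3-manifolds with nonempty convex boundary, of any regularity. If a homeomorphism $M_1\to M_2$ is an intrinsic isometry on the boundary, then it is homotopic relative to the boundary to an isometry.*

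Let $S$ be an oriented CBB($-1$) surface homeomorphic to a domain in the sphere. A *convex embedding* of $S$ is an orientation-preserving isometry onto some $\partial X$, taken up to orientation-preserving isometries of $\mathbb H^3$. It is of *circle type* if each component of $\Lambda(X)$ is a point or a round disc. Conformal embeddings $S\to\hat{\mathbb C}$ are taken up to Möbius transformations.

**Corollary E.**

(a) *Convex embeddings of $S$ correspond bijectively to conformal embeddings of $S$. In particular, the convex embedding is unique if and only if $S$ carries no nonconstant holomorphic function of finite Dirichlet integral.*

(b) *Circle-type convex embeddings of $S$ correspond bijectively to conformal maps of $S$ onto circle domains.*

(c) *There are uncountably many pairwise Möbius-inequivalent Cantor sets in $S^2$ whose convex hulls have isometric boundaries.*

### 1.2 Previous results

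For compact $X$, existence is due to Alexandrov [A2] and uniqueness to Pogorelov [Po]. Alexandrov also proved that every $S$ as above has a convex embedding [A1].

For unbounded $X$ without symmetry, rigidity was known for ideal polyhedra (Rivin [Ri]), for ideal boundaries of zero length (Luo–Luo–Rao [LLR]), and for circle-type ideal boundaries with countably many components (Zhao [Z1]).

Schlenker asked whether every boundary datum is uniquely realized [S2, Question 1.6]. He proved existence when $U$ is a union of uniform quasidiscs and the metric is smooth, with curvature in $[-1+\varepsilon,-\varepsilon]$ and bounded derivatives. His formulation imposes no analytic condition along $\partial U$; §6.4 shows that some such condition is necessary.

Bonsante, Danciger, Maloni and Schlenker proved that $\Phi_K$ is surjective and left injectivity open [BDMS].

Corollary D was known for smooth strictly convex boundary (Schlenker [S1]), and for generic polyhedral boundary and Fuchsian manifolds (Prosanov [Pr1, Pr2]). For convex cores it is Thurston's conjecture, recently proved by Dular and Schlenker [DS].

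Luo–Wu [LW], for hyperbolic metrics, and Zhao [Z2], in general, proved that $S$ has a circle-type convex embedding if it is conformal to a circle domain. Corollary E(b) classifies all such embeddings. Corollary E(c) disproves Conjecture 2 and the uniqueness part of Conjecture 3 of [LW], which is Conjecture 1 of [Z2]. It confirms an expectation stated in [LLR]. Proofs of Koebe's conjecture and of the rigidity of circle domains with removable boundary have been announced [O]. We do not use them, but E(b) transfers both to convex surfaces.

The proof of Theorem B is in the spirit of Cohn-Vossen's index method and the fixed-point arguments of He and Schramm [HS]. The new idea is to compose $f$ with a nearest-point projection, which makes every fixed point off the surface attracting. The proof does not use Pogorelov's theorem, and contains its hyperbolic case.

## 2. The nearest-point projection

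Let $p:\mathbb H^3\to X$ be the nearest-point projection; see [EM] for its basic properties.

**Lemma 2.1.** *Let $P,Q$ have distances $s,t$ from $X$ and projections $x,y$. Then*
$$\sinh^2\frac{d_H(P,Q)}2\ \ge\ \cosh s\,\cosh t\,\sinh^2\frac{d_H(x,y)}2,\tag{1}$$
*and $|x-y|\le2|P-Q|$.*

*Proof.* In the hyperboloid model, $P=x\cosh s+n\sinh s$ and $Q=y\cosh t+m\sinh t$. Here $n,m$ are tangent vectors of length at most 1, and convexity gives $\langle n,y\rangle\le0$ and $\langle m,x\rangle\le0$. The components of $n,m$ along the geodesic $xy$ therefore have nonpositive product, so $\langle n,m\rangle\le1$. Hence
$$\cosh d_H(P,Q)\ge\cosh s\cosh t\cosh d_H(x,y)-\sinh s\sinh t,$$
which implies (1).

In the ball model,
$$|P-Q|^2=(1-|P|^2)(1-|Q|^2)\sinh^2\frac{d_H(P,Q)}2,$$
and $1-|P|^2=\cosh^{-2}(d_H(0,P)/2)\ge e^{-s}(1-|x|^2)$. The second claim follows from (1) and $e^{-s}\cosh s\ge\frac12$. ∎

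Thus $p$ extends continuously to $\overline B$. It fixes $\Lambda(X)$ and sends the other ideal points into $\partial X$. Put $p(P)=p(P/|P|)$ for $|P|>1$.

Let $E(X)=(\mathbb R^3\setminus\overline X)\cup\Sigma(X)$ be the closed exterior, cut open along $\overline X$ if $X$ is degenerate. The Klein model shows that $E(X)\cong S^2\times[0,\infty)$. The map $p$ defines a continuous retraction $E(X)\to\Sigma(X)$. Each $x\in\partial X$ is the origin of an *outer normal ray*, a geodesic ray that $p$ maps to $x$.

**Lemma 2.2.** *Suppose $\Lambda(X)$ is dense at $\xi$. Write $P=\xi+(z,\tau)$, with $z\in T_\xi S^2\cong\mathbb C$ and $\tau$ the component along $\xi$. Put $r=|P-\xi|$. As $P\to\xi$ in $E(X)$,*
$$p(P)=\xi+(z,0)+o(r),\qquad \tau\ge-o(r).$$
*In particular $\tau=o(r)$ on $\Sigma(X)$.*

*Proof.* Since $P/|P|=\xi+(z,0)+O(r^2)$, we may assume $P\in\overline B\setminus\Lambda(X)$. Then $P$ and $p(P)$ lie in the closure of the outer half-space of a supporting plane at $p(P)$. The open ideal disc of this half-space misses $\Lambda(X)$ and comes within $O(r)$ of $\xi$. Its radius is therefore $o(r)$. So $P$, $p(P)$ and $P/|P|$ are within $o(r)$ of one another. ∎

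## 3. Proof of Theorem B

Subscripts $1,2$ refer to $X_1,X_2$. Let $G$ be the group of orientation-preserving isometries of $\mathbb H^3$. For $M\in G$, the hypotheses are unchanged if $(X_2,f)$ is replaced by $(MX_2,Mf)$.

Call $x\in\partial X_1$ a *normal point* of $f$ if
$$f(x)\notin X_1\text{ and }p_1(f(x))=x,\qquad\text{or}\qquad x\notin X_2\text{ and }p_2(x)=f(x).$$

**Proposition 3.1.** *For every $M\in G$, the map $Mf$ has at most two normal points. Each of them persists, slightly moved, when $M$ is perturbed.*

*Proof.* We may take $M=\mathrm{id}$. Define
$$T_1=f\circ p_1:E_1\to\overline B,\qquad T_2=f^{-1}\circ p_2:E_2\to\overline B.$$
Distinct normal points give distinct fixed points of these maps in the disjoint union of $E_1\setminus\Sigma_1$ and $E_2\setminus\Sigma_2$.

**Step 1: fixed points off the surfaces are attracting.** Let $P\in E_1\setminus\Sigma_1$ be fixed by $T_1$. Then $P\in\overline B\setminus\overline X_1$, so $p_1(P)\in\partial X_1$, and hence $P=T_1(P)\in\mathbb H^3$.

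Take a closed hyperbolic ball centred at $P$, at distance $s>0$ from $X_1$. By (1), $p_1$ multiplies lengths of curves in this ball by at most $1/\cosh s$. Since $f$ preserves lengths, $T_1$ is a strict contraction of the ball into its interior. Thus $P$ is an isolated zero of $\mathrm{id}-T_1$ of index $+1$. It persists under perturbation of $M$ by the contraction principle. The same holds for $T_2$.

By persistence, it suffices to prove the bound after an arbitrarily small perturbation of $M$.

**Step 2: general position.** If $\xi$ is a conformal point with $f(\xi)=\xi$, let $\lambda(\xi)\in\mathbb C^*$ be its multiplier. We arrange that:

$(*)$ *every $x\in\Sigma_1$ with $f(x)=x$ in $\mathbb R^3$ is a conformal point with $\lambda(x)\ne1$.*

Use an upper half-space model with $\infty\notin\Lambda_1$. Perturb by $M_{a,c}(z,t)=(az+c,at)$, where $a>0$ and $c\in\mathbb C$.

For each $x\in\partial X_1$, exactly one pair $(a,c)$ satisfies $M_{a,c}f(x)=x$. It depends locally Lipschitz continuously on $x$, so these pairs form a null set in $\mathbb R^3$. Fix $a$ near 1 for which the slice of this set is null in $\mathbb C$.

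A point $\xi\in\Lambda_1$ is fixed exactly when $c=\xi-af(\xi)$. The nonconformal points give a null set of values of $c$, by hypothesis. So do the conformal points with $af'(\xi)=1$, since a planar map sends the set where its derivative vanishes to a null set. Almost every small $c$ therefore gives $(*)$.

**Step 3: a map of degree two.** Glue $E_1$ to $E_2$ by $f$, obtaining a manifold $N\cong S^2\times\mathbb R$. Because $f$ preserves orientation, $N$ is oriented by the standard orientation on $E_1$ and the opposite one on $E_2$. Define $F:N\to\mathbb R^3$ by
$$F(P)=P-T_1(P)\ \text{ on }E_1,\qquad F(P)=T_2(P)-P\ \text{ on }E_2.$$
At the glued point $x\sim f(x)$, both formulas give $x-f(x)$. So $F$ is continuous. It is proper because the $T_i$ are bounded.

Compute its degree at a distant value by deforming the $T_i$ to zero. The part $E_1$ contributes $+1$. The part $E_2$ also contributes $+1$, since $-\mathrm{id}$ reverses the orientation of $\mathbb R^3$. Hence $\deg F=2$. For the same reason, each zero from Step 1 has index $+1$ for $F$.

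**Step 4: ideal zeros.** By $(*)$, every remaining zero is a conformal point $\xi$ with multiplier $\lambda\neq1$. Then $\Lambda_2$ is also dense at $\xi$. By Lemma 2.2,
$$T_1(P)=\xi+(\lambda z,0)+o(r),\qquad T_2(P)=\xi+(z/\lambda,0)+o(r).$$
Define a continuous comparison map on $N$ by
$$F_0(P)=P-\xi\ \text{ on }E_1,\qquad F_0(P)=T_2(P)-\xi-(P-p_2(P))\ \text{ on }E_2.$$
Near $\xi$ it equals $(z,\tau)$ on $E_1$ and $(z/\lambda,-\tau)+o(r)$ on $E_2$. Thus $|F_0|$ is comparable to $r$, and
$$F=LF_0+o(|F_0|),\qquad L(z,\tau)=((1-\lambda)z,\tau),\qquad\det L>0.$$
On $E_2$ the last coordinate of $F_0$ is at most $o(|F_0|)$. So for small $\tau>0$, the only preimage of $(0,\tau)$ near $\xi$ is $(1+\tau)\xi\in E_1$, where $F_0$ is a translation. Therefore $F_0$, and hence $F$, has an isolated zero of index $+1$ at $\xi$.

All zeros of $F$ have index $+1$, so there are exactly two. ∎

We now show that if $f$ changes an ambient distance, then some $Mf$ has three normal points.

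Take $a,b,c\in\partial X_1$ that are distinct as points of $\mathbb H^3$, and whose images under $f$ are too. For $x\in\{a,b,c\}$, choose unit-speed outer normal rays $\alpha_x$ of $X_1$ at $x$ and $\beta_x$ of $X_2$ at $f(x)$. For $s\in\mathbb R$, put $s^\pm=\max(\pm s,0)$ and
$$P_x(s)=\alpha_x(s^+),\qquad Q_x(s)=\beta_x(s^-).$$
By definition,
$$MQ_x(s)=P_x(s)\text{ with }s\ne0\quad\Longrightarrow\quad x\text{ is a normal point of }Mf.\tag2$$

For $x\ne y$, set
$$\delta_{xy}(s,t)=d_H(P_x(s),P_y(t))-d_H(Q_x(s),Q_y(t)).$$
By (1) and the triangle inequality, the two distances are $s^++t^++O(1)$ and $s^-+t^-+O(1)$. So $\delta_{xy}(s,t)=s+t+O(1)$ on $\mathbb R^2$.

The map $(s_a,s_b,s_c)\mapsto(\delta_{ab},\delta_{bc},\delta_{ca})$ is thus a bounded perturbation of an invertible linear map. By Brouwer's theorem it has a zero. At that zero, the triangles $(Q_x(s_x))$ and $(P_x(s_x))$ are congruent. A triangle lies in a plane, so the congruence can be chosen in $G$. We obtain $M\in G$ with
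$$MQ_x(s_x)=P_x(s_x)\qquad(x=a,b,c).$$

We claim that $s_a=s_b=s_c=0$. Otherwise, after relabelling, one of three cases occurs.

* *All three are nonzero.* Then $Mf$ has three normal points, by (2).
* *Only $s_c$ vanishes.* For small $\varepsilon>0$, choose $M'$ near $M$ with $M'Q_c(\varepsilon)=P_c(\varepsilon)$. Then $c$ is a normal point of $M'f$, and the normal points $a,b$ persist.
* *Only $s_a$ is nonzero.* Then $\delta_{bc}(0,0)=0$, and (1) gives $\delta_{bc}(\varepsilon,0)>0>\delta_{bc}(0,-\varepsilon)$. So $\delta_{bc}(s,t)=0$ for some small $s>0>t$. Some $M'$ near $M$ maps $Q_b(s),Q_c(t)$ to $P_b(s),P_c(t)$. Then $b,c$ are normal points of $M'f$, and the normal point $a$ persists.

Each case contradicts Proposition 3.1. Hence $d_H(a,b)=d_H(f(a),f(b))$. By continuity this holds for all $a,b\in\partial X_1$. So, as a map into $\mathbb H^3$, $f|_{\partial X_1}$ agrees with an isometry $M$.

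If $\partial X_1$ is not contained in a plane, then $MX_1$ and $X_2$ have the same boundary and share an interior point. They are therefore equal. Otherwise each $X_i$ is a half-space or is degenerate, and counting sheets shows that they are of the same kind. Composing $M$ with the reflection in that plane if necessary, we again get $MX_1=X_2$ and $M=f$ on $\partial X_1$. Finally, $M\in G$ because $f$ preserves orientation. ∎

## 4. Conformal parametrizations

Let $\mu_X$ be Euclidean area on $\Sigma(X)$, counting both sheets if $X$ is degenerate. Write $B(y,r)$ for Euclidean balls. Put $J_\varphi=|\varphi_x\times\varphi_y|$. Then $2J_\varphi\le|D\varphi|^2$, with equality exactly where $\varphi$ is conformal.

The first lemma localizes an area bound of Luo and Wu [LW].

**Lemma 4.1.** *There is an absolute constant $C$ such that $\mu_X(B(y,r))\le Cr^2$.*

*Proof.* A degenerate $X$ lies in a round sphere or a plane, so assume $X$ has interior. Choose a convex set $H$ whose closure is a neighbourhood of $B(y,r)\cap\overline B$ in $\overline B$ and whose full boundary has area $O(r^2)$. One can take a ball, a half-space, or $\mathbb H^3$. If $\Sigma(X)$ meets $B(y,r)$, the projection to $X\cap H$ maps $\Sigma(H)$ onto $\Sigma(X\cap H)\supset\Sigma(X)\cap B(y,r)$. This projection is 2-Lipschitz by Lemma 2.1. ∎

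The next proof adapts a covering argument of Malý and Martio [MM].

**Lemma 4.2.** *If $\varphi_1,\varphi_2$ are Sobolev parametrizations of convex sets, then $(\varphi_1,\varphi_2):\hat{\mathbb C}\to\mathbb R^6$ maps null sets to $\mathcal H^2$-null sets.*

*Proof.* The map $k(x)=2x/(1+|x|^2)$ to the Klein model is Lipschitz. It is also locally bi-Lipschitz in $B$ and the identity on $S^2$. So it suffices to treat $\Psi=(k\varphi_1,k\varphi_2)$.

In the Klein model, each full boundary with its Euclidean path metric is bi-Lipschitz to a round sphere. For small discs $D$ we therefore have $\operatorname{diam}k\varphi_i(D)\le C\operatorname{length}\varphi_i(\partial D)$. Put $\nu=(1+|D\varphi_1|^2+|D\varphi_2|^2)\,dA$. Averaging over radii in $[5r,10r]$ gives
$$(\operatorname{diam}\Psi(D(z,5r)))^2\le C\nu(D(z,10r)).$$
Since $\nu(D(z,r))\ge cr^2$, every $z$ has arbitrarily small radii with $\nu(D(z,10r))\le1000\,\nu(D(z,r))$.

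Given a null set, choose an open neighbourhood $O$ with $\nu(O)<\varepsilon$. Apply the $5r$-covering lemma to discs in $O$ with such radii. This covers the image by sets whose squared diameters sum to at most $C\varepsilon$. ∎

In particular, the area formula $\mu_X(\varphi(A))=\int_AJ_\varphi$ holds for Sobolev parametrizations. Conformal ones therefore satisfy
$$\int_{\varphi^{-1}(B(y,r))}|D\varphi|^2\le Cr^2.\tag3$$

**Lemma 4.3.** *Let $X_n$ be compact convex sets with interior whose closures converge, in Hausdorff distance, to the closure of a convex set $X$. Let $\varphi_n$ be conformal parametrizations of $X_n$ whose values at three fixed points have distinct limits. Then a subsequence converges, uniformly and weakly in $W^{1,2}$, to a Sobolev parametrization $\varphi$ of $X$. Whenever $\varphi(z),\varphi(z')\in\partial X$,*
$$d_{\partial X_n}(\varphi_n(z),\varphi_n(z'))\to d_{\partial X}(\varphi(z),\varphi(z'))\in[0,\infty].\tag4$$

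*Proof.* There are orientation-preserving homeomorphisms $\pi_n:\Sigma(X_n)\to\Sigma(X)$ that move points by $o(1)$. If $X$ has interior, use radial projection from an interior point. If $X$ is degenerate, work in the Klein model and take an axis orthogonal to $X$ through a relative interior point. Each half-plane bounded by the axis meets both full boundaries in arcs. Match these arcs proportionally to Euclidean arclength.

By (3), the energies of the $\varphi_n$ are bounded. The Courant–Lebesgue lemma gives, around every point, a small circle with short $\varphi_n$-image and radius bounded below independently of $n$. Its image under $\pi_n\varphi_n$ bounds a small disc in $\Sigma(X)$. By the three-point condition, this disc is the image of the inside of the circle.

So the maps $\pi_n\varphi_n$ are equicontinuous. Let $\varphi$ be a subsequential limit. As a uniform limit of homeomorphisms between spheres, it is onto and has connected fibres. It lies in $W^{1,2}$ and satisfies (3), by weak lower semicontinuity.

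Suppose $\varphi\equiv y$ on a nondegenerate continuum. Compose $\varphi$ with a logarithmic cutoff equal to 1 on $B(y,\varepsilon^2)$ and 0 off $B(y,\varepsilon)$. Summing (3) over dyadic shells, the composition has energy $O(1/|\log\varepsilon|)$. It equals 1 on the continuum and 0 on a fixed disc. This is impossible, since disjoint nondegenerate continua have positive capacity. So $\varphi$ is a homeomorphism.

Finally, (4) is Alexandrov's theorem that intrinsic distances converge when convex surfaces and points on them converge [A2, Chs. III, XII]. A proof covering unbounded and degenerate limits is in [Z2, §2.4 and Appendix A]. ∎

The next statement is close to Rajala's uniformization theorem [Ra]. We give a direct proof.

**Proposition 4.4.** *Every convex set has a conformal parametrization $\varphi$, unique up to precomposition with a Möbius transformation. Moreover, $D\varphi\ne0$ almost everywhere.*

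*Proof. Existence.* If $X$ is degenerate, use the Riemann map of the Jordan region $\overline X$ and reflect. Otherwise assume $0\in\operatorname{int}X$, and put $X_n=X\cap\overline B(0,1-1/n)$. Each $\Sigma(X_n)$ is a Lipschitz sphere, so the measurable Riemann mapping theorem gives conformal parametrizations. Normalize them at three points and apply Lemma 4.3.

The radial projections of $X\cap\partial B(0,1-1/n)$ decrease to $\Lambda(X)$. Hence $\limsup\mu_{X_n}(\Sigma(X_n))\le\mu_X(\Sigma(X))$. The limit therefore satisfies
$$\int|D\varphi|^2\le2\mu_X(\Sigma(X))=2\int J_\varphi,$$
so it is conformal.

*Uniqueness.* Let $\tilde\varphi$ be another conformal parametrization, and put $\psi=\varphi^{-1}\tilde\varphi$. Let $m(y,r)$ be the spherical area of $\varphi^{-1}(B(y,r))$. For small $r$, this preimage lies in two small discs, uniformly in $y$.

If $A$ is a continuum with $\varphi(A)\subset\overline B(y,r)$, then
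$$\operatorname{diam}A\le C\,m(y,2r)^{1/2}.\tag5$$
Indeed, let $\eta$ be $\varphi$ composed with a linear cutoff equal to 1 on $\overline B(y,r)$ and 0 off $B(y,2r)$. Integrating along parallel segments that start on $A$ and leave the support of $\eta$ gives $\operatorname{diam}A\le C\int|\nabla\eta|$. Now apply Cauchy–Schwarz and (3).

Put
$$g_r(z)=r^{-1}|D\tilde\varphi(z)|\,m(\tilde\varphi(z),2r)^{1/2}.$$
Fubini's theorem and (3) for $\tilde\varphi$ give $\int g_r^2\le C$.

In a chart, take a segment $[a,b]$ on which $\tilde\varphi$ is absolutely continuous with speed at most $|D\tilde\varphi|$. Cut it into pieces whose $\tilde\varphi$-images have length $r$, with one shorter remainder. Applying (5) to the $\psi$-image of each piece gives
$$|\psi(a)-\psi(b)|\le C\int_{[a,b]}g_r+o(1)\qquad(r\to0),$$
with a uniform error term.

Let $g$ be a weak $L^2$ limit of $g_r$ along a sequence $r\to0$. Integrating this inequality over translates of the segment bounds the difference quotients of $\psi$ by averages of $g$. Thus $\psi\in W^{1,2}$ and $|D\psi|\le Cg$. Note that $g=0$ almost everywhere on $\{D\tilde\varphi=0\}$.

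Taking $\tilde\varphi=\varphi$ shows that $D\varphi\ne0$ almost everywhere. In general, $\psi^{-1}\in W^{1,2}$ by symmetry, so $\psi^{-1}$ preserves null sets (Lemma 4.2 with $X=\mathbb H^3$). The chain rule $D\tilde\varphi=(D\varphi\circ\psi)D\psi$ therefore holds almost everywhere. Hence $\bar\partial\psi=0$, and $\psi$ is Möbius by Weyl's lemma. ∎

**Proof of the second assertion of Theorem A.** Let $\varphi$ be a conformal parametrization. Put $U=\varphi^{-1}(\partial X)$ and pull back the intrinsic metric. An isothermal parametrization $\chi$ of a piece of $\partial X$ is also locally $W^{1,2}$ and conformal almost everywhere (see §5.1). In a bi-Lipschitz chart of $\partial X$, both $\varphi$ and $\chi$ are quasiconformal. The chain rule shows that $\chi^{-1}\varphi$ is conformal. So we obtain a boundary datum, and it is unique by Proposition 4.4. ∎

**Proof of uniqueness of realizations.** Let $(X_i,\varphi_i)$, $i=1,2$, realize $(U,d)$. We may assume $U\neq\emptyset$. Put $Z=\hat{\mathbb C}\setminus U$ and $f=\varphi_2\varphi_1^{-1}$. We claim that $\varphi_1(z)$ is a conformal point of $f$ for almost every $z\in Z$.

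If some $X_i$ is degenerate, then $\int_ZJ_{\varphi_i}=0$, so $Z$ is null. Otherwise assume $0\in\operatorname{int}X_i$, and put $u_i=\varphi_i/|\varphi_i|$. These are Sobolev homeomorphisms onto $S^2$, so they are differentiable almost everywhere by the Gehring–Lehto theorem [AIM]. Since $u_i=\varphi_i$ on $Z$, we have $Du_i=D\varphi_i$ almost everywhere on $Z$.

Thus almost every $z\in Z$ is a density point at which both $Du_i$ are orientation-preserving similarities. At such a point, $\Lambda(X_i)$ is dense at $\varphi_i(z)$. Lemma 2.2 then gives $\varphi_i(z')=u_i(z')+o(|z'-z|)$, which proves the claim.

By Lemma 4.2, Theorem B applies. We get $M\in G$ such that $M\varphi_1$ and $\varphi_2$ parametrize $X_2$ conformally and agree on $U$. By Proposition 4.4 they agree everywhere. ∎

## 5. Existence

### 5.1 Conformal factors

Let $\sigma$ be the spherical line element and $\Delta$ its Laplacian. We use the following description of a boundary datum ([Re, §7], [AmB]; see also [Z2, Appendix B]). The metric $d$ is the length metric of $h=e^w\sigma$, and its area measure is $e^{2w}dA$. The function $w$ is locally the sum of a superharmonic function and a continuous function, and in the sense of distributions
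$$\Delta w\le1+e^{2w}.\tag6$$
In particular, $w$ is lower semicontinuous and is everywhere the limit of its averages over small discs. We always use this representative.

We also use two elementary facts about lower semicontinuous densities that are locally bounded away from zero.

1. The length of a curve in the induced metric is the integral of the density. Computing speeds along almost every line shows that an isometry from $h$ into a convex surface is locally $W^{1,2}$ and conformal almost everywhere.
2. If such densities on $\hat{\mathbb C}$ increase to a limit, their distances increase to the distance of the limit. To see this, apply Arzelà–Ascoli to almost minimizing curves, then lower semicontinuity of length and monotone convergence.

**Lemma 5.1.** *If $w$ is bounded on $\hat{\mathbb C}$ and satisfies (6), then $e^w\sigma$ is CBB($-1$).*

*Proof.* Put $w_t=e^{t\Delta}w$. Since $\Delta w\le C$, the functions $w_t-Ct$ increase to $w$ as $t\downarrow0$. The error $q_t=e^{t\Delta}(e^{2w})-e^{2w_t}$ is nonnegative and tends to 0 in $L^2$.

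Put $c=2\inf e^{2w}$ and solve $(c-\Delta)\eta_t=q_t$. Then $\eta_t\ge0$ and $\eta_t\to0$ uniformly. Moreover,
$$\Delta(w_t+\eta_t)\le1+e^{2w_t}+c\eta_t\le1+e^{2(w_t+\eta_t)}.$$
So the smooth metrics $e^{w_t+\eta_t}\sigma$ have curvature $\ge-1$. Their distances converge to that of $e^w\sigma$, and the comparison inequalities pass to the limit. ∎

We need a nonsmooth form of the Ahlfors–Yau Schwarz lemma.

**Lemma 5.2.** *If $U$ omits at least three points, then $h\ge\rho_U$, the Poincaré metric of $U$.*

*Proof.* Lift $h$ to the universal cover $\mathbb D$ of a component, where it is a complete CBB($-1$) metric $e^v|dz|$. It suffices to prove the inequality at Lebesgue points. So assume 0 is a Lebesgue point of $e^v$, with value $a$. We must show $a\ge2$.

Let $r$ be the distance from 0, and put $A_\varepsilon=\{r\le\varepsilon\}$. Integrating $e^v$ along radii shows that the Euclidean area of $A_\varepsilon$ is at least $(1-o(1))\pi(\varepsilon/a)^2$.

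Put $\eta=\log\coth(\max(r,\varepsilon)/2)$. It equals $L=\log\coth(\varepsilon/2)$ on $A_\varepsilon$, and tends to 0 at $\partial\mathbb D$ by completeness. By Bishop–Gromov comparison [BBI], $r$ pushes the area measure forward to a measure at most $2\pi\sinh r\,dr$. Hence
$$\int|\nabla\eta|^2\le\int_\varepsilon^\infty\frac{2\pi\,dr}{\sinh r}=2\pi L.$$
So $A_\varepsilon$ has capacity at most $2\pi/L$ in $\mathbb D$. By symmetrization, its Euclidean area is at most $\pi e^{-2L}=\pi\tanh^2(\varepsilon/2)$. Letting $\varepsilon\to0$ gives $a\ge2$. ∎

**Lemma 5.3.** *Let $\varphi_n$ be conformal parametrizations of compact convex sets $X_n$ with interior, inducing line elements $g_n$. Let $(V,g)$ be a boundary datum with $g_n\le g$ and $g_n\to g$ pointwise on $V$. Suppose $\varphi_n(z_0)=0$ for a fixed $z_0\in V$. Then Lemma 4.3 applies to a subsequence, and the limit satisfies $\varphi(V)\subset\partial X$.*

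*Proof.* The $\varphi_n$ are 1-Lipschitz from $(V,g)$ to $\mathbb H^3$. Pass to a subsequence such that $\overline X_n$ converges and $\varphi_n$ converges uniformly on a closed disc $D\subset V$ about $z_0$. The hyperbolic area of $\varphi_n(D)$ tends to the $g$-area of $D$, which is positive.

The limit of $\varphi_n(D)$ cannot lie in a geodesic segment. Indeed, by monotonicity of area for nested convex bodies, the part of a convex surface in a thin neighbourhood of a segment has small area. So the limit set has dimension at least 2, and the three-point condition holds.

If $\varphi(z)$ were ideal for some $z\in V$, the Lipschitz bound would make $\varphi$ constant near $z$. This contradicts injectivity. ∎

### 5.2 Construction of the realization

Let $(U,d)$ be a boundary datum with $U\ne\emptyset$, and put $Z=\hat{\mathbb C}\setminus U$.

If $Z$ has at most two points, Alexandrov's theorems [A1, A2] give an isometry $F:(U,d)\to\partial X$, which we may take orientation-preserving. For a conformal parametrization $\varphi$ of $X$, the conformal embedding $\varphi^{-1}F$ extends to a Möbius map $m$. Then $\varphi m$ is a realization. So assume $Z$ has at least three points.

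**Step 1: compact approximations.** Put $h=\infty$ on $Z$ and $h_n=\min(h,n\sigma)$. A smooth version of this truncation appears in [S2].

By Lemma 5.2, $h/\sigma\to\infty$ at $\partial U$, so $h_n=n\sigma$ near $Z$. By Kato's inequality, (6) is preserved by taking the minimum with a constant. Lemma 5.1 shows that $h_n$ is CBB($-1$).

Alexandrov's theorem gives compact convex sets $X_n$ and orientation-preserving isometries $\varphi_n:(\hat{\mathbb C},h_n)\to\partial X_n$. These are conformal parametrizations. Each $X_n$ has interior, since $h_n$ has positive curvature on an open set.

Normalize $\varphi_n(z_0)=0$ for some $z_0\in U$. Pass to the subsequence given by Lemma 5.3, with limit $\varphi:\hat{\mathbb C}\to\Sigma(X)$. Since $h_n\uparrow h$, (4) shows that $\varphi$ is isometric on $U$.

Let $\xi\in Z$. By Lemma 5.2, $h$ dominates the Poincaré metric of a sphere punctured at $\xi$ and two other points. So the $h_n$-distance from $\xi$ to any other point tends to infinity. By (4), $\varphi(\xi)\notin\partial X$. Thus $\varphi(U)=\partial X$.

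It remains to prove that $\varphi$ is conformal almost everywhere on $Z$.

**Step 2: blow-ups at density points are horoballs.** For $\xi\in Z$, let $\theta_n(\xi)$ be the largest angle at $\varphi_n(\xi)$ between an outer normal of $X_n$ and the direction pointing away from 0. We claim that $\theta_n(\xi)\to0$ at every density point $\xi$ of $Z$.

Rotate so that $\xi=0$, and fix $R$. There are $\delta_n=o(1/n)$ such that every point of the disc $D(0,R/n)$ lies within $10\delta_n$ of three points of $Z$ that are mutually $\delta_n$-separated. Compare $h$ with the Poincaré metric of the complement of these three points. This gives $h\ge c\,\delta_n^{-1}\sigma$ on the disc, so $h_n=n\sigma$ there for large $n$.

The pullbacks $g_n$ of $h_n$ by $z\mapsto z/n$ therefore satisfy $g_n\le2|dz|$, and they converge to $2|dz|$ locally uniformly on $\mathbb C$. Choose $M_n\in G$ with $M_n\varphi_n(\xi)=0$. Apply Lemma 5.3 to any subsequence of the maps $z\mapsto M_n\varphi_n(z/n)$.

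The limit parametrizes a convex set $Y$ and is isometric on $(\mathbb C,2|dz|)$. It sends $\infty$ to an ideal point, because $\mathbb C$ has infinite diameter. So it realizes the datum $(\mathbb C,2|dz|)$. A horoball realizes this datum too. By the uniqueness already proved, $Y$ is a horoball.

The points $M_n(0)\in M_nX_n$ leave every compact set, since $\varphi(\xi)$ is ideal. They must converge to the only ideal point of $Y$. Supporting planes of $M_nX_n$ at 0 converge to the tangent plane of the horosphere, which is orthogonal to the direction of that point. This proves the claim.

**Step 3: conformality on $Z$.** By Egorov's theorem, it suffices to treat a compact set $A\subset Z$ on which $\theta_n\to0$ uniformly. Put $u_n=\varphi_n/|\varphi_n|$ near $A$.

For large $n$, $u_n$ is injective on $A$: where $\theta_n<\pi/2$, the point $\varphi_n(z)$ is the last point of $X_n$ on its ray from 0. Also $J_{u_n}\ge J_{\varphi_n}\cos\theta_n$ almost everywhere on $A$, and $u_n\to\varphi$ uniformly on $A$. Since $\varphi(A)\subset S^2$ is compact,
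$$\int_A|D\varphi|^2\le\liminf2\int_AJ_{\varphi_n}\le\limsup2\,\mathcal H^2(u_n(A))\le2\,\mathcal H^2(\varphi(A))=2\int_AJ_\varphi.$$
So $\varphi$ is conformal almost everywhere on $A$. This completes the proof of Theorem A. ∎

## 6. Consequences

### 6.1 Proof of Corollary C

By [BDMS], $\Phi_K$ is surjective. That paper also shows that the isometries $V^\pm$ from half-planes of curvature $K$ onto the two surfaces extend continuously to homeomorphisms from the ideal circle onto $C$.

Let $\varphi$ be a conformal parametrization of the convex set between the two surfaces. The maps $\varphi^{-1}V^\pm$ are Riemann maps of the two sides of the Jordan curve $\varphi^{-1}(C)$. So the conformal welding of this curve is $\Phi_K(C)$.

A quasisymmetric welding determines the pair of Riemann maps up to a common Möbius transformation, because quasicircles are conformally removable [AIM]. Hence $\Phi_K(C)$ determines the boundary datum with its three marked points. By Theorem A, it determines the normalized curve $C$. ∎

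### 6.2 Proof of Corollary D

The universal cover of $M_i$ develops onto a convex set $X_i\neq\mathbb H^3$. The group $\Gamma=\pi_1M_1$ acts properly and cocompactly on $X_i$ through a representation $\rho_i$. The lifted homeomorphism is an equivariant quasi-isometry, so it extends to a homeomorphism $f:\Sigma(X_1)\to\Sigma(X_2)$. After reflecting $X_2$ if necessary, $f$ preserves orientation.

For $\gamma\in\Gamma$, let $O_\gamma\subset\partial\Gamma$ be the set of endpoints of word-geodesic rays from the identity through $\gamma$. For each $n$, the sets $O_\gamma$ with $|\gamma|=n$ cover $\partial\Gamma$. By the Morse lemma, the image of $O_\gamma$ in $\Lambda(X_i)$ has diameter at most $Ce^{-d_H(0,\rho_i(\gamma)0)}$.

Both series
$$\sum_{\gamma\in\Gamma}e^{-2d_H(0,\rho_i(\gamma)0)},\qquad i=1,2,$$
converge, because both domains of discontinuity are nonempty. Letting $n\to\infty$ shows that the whole graph of $f|_{\Lambda(X_1)}$ is $\mathcal H^2$-null.

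Theorem B gives an isometry $X_1\to X_2$ extending $f|_{\partial X_1}$. Such an extension is unique, hence equivariant. Geodesic interpolation gives the homotopy. ∎

### 6.3 Proof of Corollary E

We first record a classical fact.

**Lemma 6.1.** *If $X$ has interior and $\partial X$ is locally isometric to $\mathbb H^2$, then $X$ is the convex hull of $\Lambda(X)$.*

*Proof.* Otherwise a plane cuts a compact cap with interior off $X$. Approximate a large compact part of $X$ by smooth convex bodies. In the Klein model, their caps have Euclidean Gauss images of area bounded below. On compact sets this area is comparable to $\int(K+1)\,dA$, by the Gauss equation. Curvature and area measures converge weakly [A2]. So the sum of the curvature and area measures of $\partial X$ is nonzero, a contradiction. ∎

**(a)** Send a convex embedding $F:S\to\partial X$ to $\varphi^{-1}F$, where $\varphi$ is a conformal parametrization of $X$. This is a bijection by Theorem A. By Ahlfors and Beurling [AB], every conformal embedding of a domain is Möbius exactly when the domain carries no nonconstant holomorphic function of finite Dirichlet integral.

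**(b)** If $S=\mathbb H^2$, both sets have one element, by Lemma 6.1. Exclude this case. When no disc components occur, use the correspondence in (a). Otherwise we use Koebe's device of repeated reflection.

*From circle domains to convex sets.* Identify $S$ with a circle domain $U$. Let $s_j$ be the reflections in its boundary circles $c_j$. The images of $U$ under the group they generate are pairwise disjoint. Give their union $\hat U$ the invariant metric, and let $(\hat X,\hat\varphi)$ realize this datum. The set $\hat X$ has interior, since $\partial\hat X$ is disconnected and $S\ne\mathbb H^2$.

By uniqueness, $\hat\varphi s_j=t_j\hat\varphi$ for an orientation-reversing isometry $t_j$. This isometry fixes the ideal Jordan curve $\hat\varphi(c_j)$ pointwise. So $t_j$ is a reflection, and the curve is a round circle.

Assume $0\in\operatorname{int}\hat X$. Let $X$ be the union of the segments from 0 to $\hat\varphi(U)$ and the rays from 0 that miss $\hat\varphi(U)$. It is closed, connected and locally convex, hence convex, and $\partial X=\hat\varphi(U)$. The homeomorphism $\hat\varphi/|\hat\varphi|$ carries $U$ onto $S^2\setminus\Lambda(X)$ and each $c_j$ onto a round circle. So $X$ is of circle type.

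*From convex sets to circle domains.* Let $S=\partial X$ be of circle type. Then $X$ contains the half-spaces over its ideal discs. Their boundary planes are disjoint and locally finite. None of them touches $\partial X$, since otherwise $X$ would be that half-space.

The reflections $t_j$ in these planes generate a group $\Gamma$, and the translates of the region between the planes form a locally finite tiling. Hence $\hat X=\bigcap_{\gamma\in\Gamma}\gamma X$ has boundary $\bigsqcup_\gamma\gamma(\partial X)$ and contains the planes in its interior.

Let $\hat\varphi$ be a conformal parametrization of $\hat X$. By Proposition 4.4, each $s_j=\hat\varphi^{-1}t_j\hat\varphi$ is anti-Möbius. Its fixed set is a Jordan curve, hence a round circle. The same radial homeomorphism as before shows that $U=\hat\varphi^{-1}(\partial X)$ is a circle domain.

In both constructions, $\hat X$ is the intersection of the reflected copies of $X$, and its datum is the union of the reflected copies of $U$. By Theorem A, the constructions are mutually inverse.

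**(c)** Let $Z$ be a Cantor set of positive area, and let $S=\hat{\mathbb C}\setminus Z$ with its Poincaré metric. For $|t|<1$, solve the Beltrami equation with coefficient $t\mathbf 1_Z$. The solutions restrict to pairwise inequivalent conformal embeddings of $S$, whose complements are Cantor sets of positive area.

By (a), they give distinct convex embeddings $S\to\partial X_t$. Each $\Lambda(X_t)$ is a Cantor set, and it has positive area by Proposition 4.4. So $X_t$ has interior, and it is the convex hull of $\Lambda(X_t)$ by Lemma 6.1. The isometry group of $S$ is countable. Hence each congruence class contains $X_t$ for only countably many $t$. ∎

### 6.4 The Sobolev condition

In [S2], a realization is only required to be a homeomorphism $\tilde\varphi:\hat{\mathbb C}\to\Sigma(X)$ that maps $U$ isometrically onto $\partial X$ and is conformal on the interior of the complement of $U$. Theorem A gives existence in this weaker sense, and it also decides uniqueness.

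If $\varphi$ is a conformal parametrization of $X$, then $k=\varphi^{-1}\tilde\varphi$ is a homeomorphism of $\hat{\mathbb C}$ that is conformal off $\partial U$. Conversely, every such $k$ arises, by realizing the datum $(k(U),k_*d)$. So the pair $(X,\tilde\varphi)$ is unique up to isometry exactly when $\partial U$ is conformally removable.
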